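# Frames of polynomial norm in even unimodular lattices, and the existence problem for extremal Type II $\mathbb Z_{2k}$-codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every even unimodular lattice of rank $n$ contains $n$ pairwise orthogonal vectors of norm $2k$, for every integer $k\ge n^8$. The true threshold is at least of order $n^2$. We also prove the bound $d_E\le 4k\lfloor n/24\rfloor+4k$ for Type II $\mathbb Z_{2k}$-codes for all $n$ and $k$, and show that equality forces $n<600000$. Consequently, apart from finitely many pairs $(n,k)$, an extremal Type II $\mathbb Z_{2k}$-code of length $n$ exists if and only if an extremal even unimodular lattice of rank $n$ exists.

## 1. Introduction

Throughout, $n=2\kappa$ is a positive multiple of 8, and lattices are positive definite.

A *Type II $\mathbb Z_{2k}$-code* is a self-dual code whose Euclidean weights are all divisible by $4k$. Construction A turns such a code $C$, of minimum Euclidean weight $d_E(C)$, into an even unimodular lattice $A(C)$ of minimum $\min\{2k,d_E(C)/2k\}$. An even unimodular lattice arises in this way exactly when it contains a *$2k$-frame*, that is, $n$ pairwise orthogonal vectors of norm $2k$ [BDHO, HM2]. It is *extremal* if its minimum attains the upper bound $2\lfloor n/24\rfloor+2$.

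### Previous results

The inequality
$$d_E(C)\le 4k\lfloor n/24\rfloor+4k \tag{1}$$
was known for $k=1$ [MS], $k=2$ [BSBM], $k\le6$ [HM1], and $k\ge\lfloor n/24\rfloor+2$ [BDHO]. It was therefore known for every $k$ only when $n\le136$. Codes attaining (1) are called *extremal*. Their nonexistence in large lengths was known for a few small values of $k$ [Zh, Mi].

Chapman [Cha] and Gulliver–Harada [GH] found $2k$-frames in the Leech lattice for all $k\ge2$. Harada and Miezaki [HM2] constructed extremal codes for all $k$ when $n\le64$, and for even $k\ge4$ when $n=72$. They asked about odd $k$ at length 72. All these constructions use special lattices.

In a fixed rank, Hecke correspondences equidistribute [COU, Che]. Applied to frames, however, an argument using only the spectral gap needs $k$ of size $n^{\Omega(n)}$.

### New results

Let $\mathcal X$ be the set of isometry classes of even unimodular lattices of rank $n$. Let $m_n=\sum_{L\in\mathcal X}|O(L)|^{-1}$ be its mass, and give $\mathcal X$ the probability measure $\mu(L)=(m_n|O(L)|)^{-1}$.

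**Theorem 1.**

1. If $k\ge n^8$, every $L\in\mathcal X$ contains a $2k$-frame.
2. If $k\ge n^4$, the lattices with no $2k$-frame have measure at most $2^{-n}$.
3. If $k\le n^2/4000$ and $n$ is large, the lattices with a $2k$-frame have measure at most $e^{-cn^2}$, for an absolute constant $c>0$.

Parts 1 and 2 come from a mixing theorem that is uniform in the rank. For a prime $p$, call an even unimodular lattice $L'$ a *$p$-step* from $L$ if $pL\subset\sqrt p\,L'\subset L$. This relation is symmetric. The $p$-steps correspond to the $\prod_{i=0}^{\kappa-1}(1+p^i)$ maximal totally singular subspaces of $L/pL$.

Let $P_p(L,M)$ be the proportion of $p$-steps from $L$ that are isometric to $M$. For $k=\prod p^{a_p}$, let $P_k=\prod P_p^{a_p}$ be the matrix product.

**Theorem 2.** For all $L,M\in\mathcal X$ and all $k\ge n^8$,
$$\left|\frac{P_k(L,M)}{\mu(M)}-1\right|\le2^{-n}.$$
In particular, $L$ contains a sublattice isometric to $\sqrt k\,M$.

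**Theorem 3.** Inequality (1) holds for all $n$ and $k$. If $n\ge600000$, it is strict for every $k$.

**Corollary 4.**

1. For $k\ge n^8$, the largest minimum Euclidean weight of a Type II $\mathbb Z_{2k}$-code of length $n$ is exactly $2k\max_{L\in\mathcal X}\min(L)$.
2. Outside the finite set $\{(n,k):n<600000,\ k<n^8\}$, an extremal Type II $\mathbb Z_{2k}$-code of length $n$ exists if and only if an extremal even unimodular lattice of rank $n$ exists.
3. For $n=72,80,88$, extremal Type II $\mathbb Z_{2k}$-codes exist for every $k\ge n^8$.
4. For odd $k\ge n^8$, the maximum in part 1 is attained by a code with any prescribed binary Type II code as its reduction modulo 2.

Part 3 answers the question of [HM2] for all but finitely many $k$. Part 4 answers Questions 1 and 2 of [Ha] for all large odd $k$. We do not decide the small values of $k$ at length 72, including the binary case. Nor do we determine the optimal exponents in Theorem 1.

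To prove Theorem 2, we decompose the functions on $\mathcal X$ according to a *depth* $g$. In depth $g$, the operator $P_k$ has norm $k^{-\Omega(gn)}$, while a function of $L^2$-norm one is bounded pointwise by $n^{O(gn)}$. The second estimate, Proposition 9, is the main new ingredient. The strategy of balancing large eigenvalues against their rarity goes back to Sarnak and Xue [SX].

## 2. Quoted results on automorphic forms

Put $H=L^2(\mathcal X,\mu)$. It is the orthogonal sum of the joint eigenspaces $\mathcal E$ of the Hecke algebra of $O_n$. Each $\mathcal E$ has Satake parameters $c_p(\mathcal E)\in SO_n(\mathbb C)$, which we identify with their multisets of eigenvalues.

By Kneser's connectivity theorem, the constants form a single eigenspace $\mathbf 1$. Its parameter is $\{p^{\pm i}:0\le i<\kappa\}$, with $1$ counted twice. A general reference for this setting is [CL].

**(Q1) Satake transform** [CL, §6.2]. The operators $P_p$ are self-adjoint, commute, and preserve each $\mathcal E$. On $\mathcal E$,
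$$P_p^2=\frac{\det(1+c_p(\mathcal E))}{\det(1+c_p(\mathbf 1))}.$$
Indeed, the unnormalized operator is the "perestroika" of [CL]. Its Satake transform is $p^{\kappa(\kappa-1)/4}$ times the sum of the two half-spin characters.

**(Q2) Arthur parameters** [Ar, Ta]; see also [CL, §8.5] and Taïbi's appendix to [Che]. To each $\mathcal E$ is attached a formal sum $\bigoplus_i\pi_i[d_i]$. Here $\pi_i$ is a self-dual unitary cuspidal representation of $GL_{n_i}/\mathbb Q$, unramified at all primes, and $\sum n_id_i=n$. For every $p$,
$$c_p(\mathcal E)=\bigsqcup_i\{\alpha\,p^{(d_i+1)/2-j}:\alpha\in c_p(\pi_i),\ 1\le j\le d_i\}.$$
The analogous union of infinitesimal characters is $\{\pm(\kappa-1),\dots,\pm1,0,0\}$. By [JS], every $\alpha\in c_p(\pi_i)$ satisfies $p^{-1/2}<|\alpha|<p^{1/2}$.

The inputs left pending in [Ar] are supplied by the preprints [AGIKMS, HD]. Theorem 3 does not use any result of this section.

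For $Z=X+iY$ in the Siegel upper half-space $\mathfrak H_g$, put
$$\theta_L(Z)=\sum_{x\in L^g}e^{\pi i\operatorname{tr}(\operatorname{Gram}(x)Z)},\qquad \Theta_gf=\sum_L\mu(L)f(L)\theta_L .$$
These are modular forms of weight $\kappa$ for $\Gamma_g=Sp_{2g}(\mathbb Z)$.

**(Q3) Eichler commutation** [Ra; CL, §7.1]. Let $g<\kappa$. Each Hecke operator $T$ of $O_n$ satisfies $\Theta_gT=T'\Theta_g$ for a Hecke operator $T'$ of $Sp_{2g}$. If $\varphi\in\mathcal E$ and $F=\Theta_g\varphi\ne0$, then $F$ is an eigenform, and its standard parameter satisfies
$$c_p(\mathcal E)=c_p(F)\sqcup\{p^j:j\in\mathbb Z,\ |j|\le\kappa-g-1\}.$$

**(Q4) Poles and theta lifts** [Mœ; GJS, Theorem 1.1]. Let $\sigma$ be an irreducible cuspidal representation of the orthogonal group of a rational quadratic space of dimension $2\kappa$ and trivial discriminant. Suppose its partial standard $L$-function has a pole at the integer $s=\kappa-g>0$. Then there is an automorphic character $\varepsilon=\bigotimes\varepsilon_v$, with each $\varepsilon_v\in\{1,\det\}$, such that $\sigma\otimes\varepsilon$ has nonzero theta lift to $Sp_{2g}$.

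Use the invariant measure $\det Y^{-g-1}dX\,dY$ to define the Petersson product. By Siegel, $\Gamma_g\backslash\mathfrak H_g$ has volume
$$V_g=2\prod_{j=1}^g(j-1)!\,\pi^{-j}\zeta(2j).$$
For a cusp form $F$, put $\Theta_g^*F(L)=\langle F,\theta_L\rangle$.

**(Q5) Pullback formula.** Let $\kappa>2g+1$. By Siegel's theorem, the $\mu$-average of the theta series of genus $2g$ is the Siegel Eisenstein series. The formula of Garrett [Ga] and Böcherer [Bö] then gives, for a cuspidal eigenform $F$,
$$\Theta_g\Theta_g^*F=\frac{2^{1-g\kappa}}{a_g}\,\frac{L(\kappa-g,F,\mathrm{St})}{\zeta(\kappa)\prod_{j=1}^g\zeta(2\kappa-2j)}\,F,$$
where
$$a_g=2^{-g(g+3)/2}\pi^{-g(g+1)/2}\prod_{j=0}^{g-1}\frac{\Gamma(\kappa-j/2)}{\Gamma(\kappa-(g+1+j)/2)}.$$

## 3. Depth and eigenvalues

In (Q2), a constituent with $n_i=1$ is an unramified quadratic character, and hence is trivial. Call $1[d]$ a *trivial block*. The infinitesimal character shows that $d$ is odd and that at most one trivial block has $d>1$.

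If the largest trivial block of $\mathcal E$ is $1[n-2g-1]$, say that $\mathcal E$ has **depth** $g$. If there is no trivial block, give $\mathcal E$ depth $\kappa$. Let $H_g$ be the sum of the eigenspaces of depth $g$. Depth zero forces the parameter $1[n-1]\oplus1[1]$, so $H_0$ consists of the constants.

A *string of length $d$* is a progression $t-\frac{d-1}2,\dots,t+\frac{d-1}2$ of step 1, with $|t|\le\frac12$. Nontrivial constituents have $n_i\ge2$. So (Q2) describes the multiset $\{\log_p|\beta|:\beta\in c_p(\mathcal E)\}$ as follows.

- If $1\le g<\kappa$, it consists of the integers $j$ with $|j|\le\kappa-g-1$, together with strings of length at most $g$ and total length $2g+1$.
- If $g=\kappa$, it consists of strings of length at most $\kappa$ and total length $2\kappa$.

**Lemma 5.** For $1\le g\le\kappa$, the norm of $P_k$ on $H_g$ is at most $k^{-w(g)/2}$, where
$$w(g)=g\kappa-\tfrac34g^2-\tfrac32g-2.$$

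*Proof.* It suffices to treat a prime $k=p$. The function $\ell(x)=\log_p(p^{x/2}+p^{-x/2})$ is even, convex and $\frac12$-Lipschitz, and
$$|x|/2\le\ell(x)\le |x|/2+\log_2(1+2^{-|x|}).$$
Since $\prod|\beta|=1$, we have $\log_p|\det(1+c_p(\mathcal E))|\le\sum_\beta\ell(\log_p|\beta|)$. Equality holds for $\mathcal E=\mathbf 1$.

The sum of $\ell$ over a string of length $d$ is an even convex function of $t$. It is therefore at most
$$b(d)=\sum_{j=1}^d\ell(j-d/2).$$
We have $b(0)=0$, and $b$ is convex because
$$b(d+1)+b(d-1)=\sum_{j=1}^d\Big(\ell\big(j-\tfrac d2-\tfrac12\big)+\ell\big(j-\tfrac d2+\tfrac12\big)\Big)\ge2b(d).$$

Next, $\sum_{j=1}^d|j-d/2|\le(d^2+1)/4$. The term $\log_2(1+2^{-|x|})$ is at most $\frac12$ for $|x|\ge\frac32$. The remaining such terms in $b(d)$ exceed $\frac12$ by at most $\frac34$ in total. Hence
$$b(d)\le d^2/8+d/2+7/8.$$

Suppose $g<\kappa$. By convexity, the strings contribute at most $2b(g)+b(1)$. Cancelling the largest trivial block in (Q1) gives
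$$\log_p\|P_p|_{\mathcal E}\|^2\le2b(g)+b(1)-\ell(0)-2\sum_{i=\kappa-g}^{\kappa-1}\ell(i).$$
As $b(1)-\ell(0)\le\frac14$, the right side is at most
$$g^2/4+g+2-g\kappa+g(g+1)/2=-w(g).$$
For $g=\kappa$, the corresponding bound is $2b(\kappa)-\kappa(\kappa-1)/2\le-w(\kappa)$. ∎

## 4. A pointwise bound in small depth

In this section $n\ge32$ and $1\le g\le\kappa/3$.

**Lemma 6.** The map $\Theta_g$ sends $H_g$ into the cusp forms. On each eigenspace $\mathcal E\subset H_g$, the operator $\Theta_g^*\Theta_g$ is a scalar of absolute value at least $2^{-g\kappa}/a_g$.

*Proof.* Let $0\ne\varphi\in\mathcal E$.

*Step 1: $\Theta_g\varphi\ne0$.* Fix $L_0\in\mathcal X$, and put
$$V=L_0\otimes\mathbb Q,\qquad K=O(V_{\mathbb R})\times\prod_pO(L_0\otimes\mathbb Z_p).$$
Then $\mathcal X=O_V(\mathbb Q)\backslash O_V(\mathbb A)/K$. Write $L_h\subset V$ for the lattice attached to $h$. The function $\varphi$ generates an irreducible representation, which is cuspidal because $V$ is anisotropic.

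Its standard $L$-function is $\prod_{|j|\le\kappa-g-1}\zeta(s-j)$ times an Euler product whose parameters have absolute value at most $p^{g/2}$. The latter product converges absolutely near $s=\kappa-g$, so the $L$-function has a pole there. By (Q4), there are a sign character $\varepsilon$ and a Schwartz–Bruhat function $\Phi$ on $V_{\mathbb A}^g$ with
$$\int_{O_V(\mathbb Q)\backslash O_V(\mathbb A)}\varphi(h)\varepsilon(h)\sum_{x\in V^g}\Phi(h^{-1}x)\,dh\ne0. \tag{2}$$
After averaging over $K$, we may assume that $\Phi(ux)=\varepsilon(u)\Phi(x)$ for all $u\in K$.

At every place $v$, each $x\in V_v^g$ is fixed by a reflection in $K_v$. This is clear at infinity. At a prime $p$, the vectors of $L_0\otimes\mathbb Z_p$ orthogonal to $x$ form a direct summand of rank greater than $\kappa$. Its reduction modulo $p$ cannot be totally singular. It therefore contains a vector $z$ with $(z,z)/2$ a unit, and we take the reflection in $z$. Since $\Phi\ne0$, it follows that $\varepsilon$ is trivial.

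Choose a Gram matrix $T$ for which the tuples with $\operatorname{Gram}(x)=T$ contribute a nonzero amount to (2). Such tuples lie in a single $O(V_{\mathbb R})$-orbit. Each gives an isometric embedding $\mathbb Q^g/\ker T\to V$. Let $N$ be the preimage of $L_h$ under this embedding.

Witt's extension theorem holds for direct summands of even unimodular $\mathbb Z_p$-lattices, including $p=2$ [Kn, §4]. Hence $N$ determines the $K$-orbit of $h^{-1}x$. Only finitely many $N$ contribute, because $N$ is integral and $\Phi$ has compact support in the finite adeles.

The inner sum over these tuples is thus a fixed finite linear combination of the numbers of primitive embeddings $N\to L_h$, with $\operatorname{rank}N\le g$. By Möbius inversion over the integral overlattices of $N$, it is a fixed linear combination of Fourier coefficients of $\theta_{L_h}$. Therefore $\Theta_g\varphi\ne0$.

*Step 2: cuspidality.* For $g=1$ we have $\Theta_0\varphi=\langle\varphi,1\rangle=0$. For $g>1$, if $\Theta_{g-1}\varphi\ne0$, then (Q3) gives $p^{\kappa-g}\in c_p(\mathcal E)$. This is impossible in depth $g$. So $F=\Theta_g\varphi$ is a cusp form.

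*Step 3: the scalar.* The $2g+1$ elements of $c_p(F)$ have absolute value at most $p^{g/2}$, and $\kappa-3g/2\ge\kappa/2$. Thus the quotient of Euler products in (Q5) has absolute value at least
$$\zeta(\kappa/2)^{-(3g+2)}\ge\zeta(\kappa/2)^{-\kappa-2}\ge\tfrac12.$$
By (Q3) and the self-adjointness of Hecke operators, $F$ is orthogonal to $\Theta_g\mathcal E'$ for every $\mathcal E'\ne\mathcal E$. Hence $\Theta_g^*F\in\mathcal E$. The lemma now follows from (Q5), since $\Theta_g$ is injective on $\mathcal E$. ∎

The next lemma uses the polynomial method as in Regev and Stephens-Davidowitz [RS].

**Lemma 7.** For $L\in\mathcal X$, $v\in L\otimes\mathbb R$ and $y>0$,
$$\sum_{x\in L}e^{-\pi y|x+v|^2}\le2^\kappa\max(1,y^{-\kappa}).$$

*Proof.* By Poisson summation and monotonicity in $y$, it suffices to treat $v=0$ and $y=1$.

For $z\in L$ of norm at most $m$, consider the polynomial
$$\prod_{j=-m}^{(z,z)-1}\big((z,x)-j\big)$$
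in $x$. It has degree at most $2m$. It is nonzero at $z$ and vanishes at every other $x\in L$ with $|x|\le|z|$. These polynomials are therefore linearly independent, so $L$ has at most $\binom{n+2m}{n}$ vectors of norm at most $m$. Consequently
$$\sum_{x\in L}e^{-\pi|x|^2}\le\sum_{d\ge0}\binom{n+d}{n}e^{-\pi d/2}=(1-e^{-\pi/2})^{-n-1}\le1.27^{\,n+1}\le2^\kappa.\qquad∎$$

For a form $F$ of weight $\kappa$, write $|F|^*(Z)=\det Y^{\kappa/2}|F(Z)|$. This function is $\Gamma_g$-invariant. We now show that cusp forms are small wherever a theta series can be large. The use of the maximum principle is in the spirit of [PY].

**Lemma 8.** For each $Z\in\mathfrak H_g$ there are an integer $0\le r\le g$ and a real $y>0$ such that, for every $L\in\mathcal X$ and every cusp form $F$ of weight $\kappa$,
$$|\theta_L|^*(Z)\le2^{g\kappa}(\kappa/4)^{(g-r)\kappa/2}\,y^{r\kappa/2}, \tag{3}$$
$$|F|^*(Z)\le\big(2^{\kappa/2}e^{-\pi y/2}\big)^r\sup|F|^*. \tag{4}$$

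*Proof.* Give $\Omega=\mathbb Z^g\times\mathbb Z^g$ the standard alternating form and the Euclidean norm $Y^{-1}[a+Xb]+Y[b]$. This is a symplectic lattice: the two forms are related by an orthogonal complex structure, and the determinant is 1. Changing the symplectic basis corresponds to moving $Z$ by $\Gamma_g$. For a primitive vector $v$, the symplectic quotient $v^\perp/\mathbb Zv$, with the quotient metric, is again a symplectic lattice.

Choose a shortest nonzero vector $v_1\in\Omega$, then a shortest nonzero vector $v_2\in v_1^\perp/\mathbb Zv_1$, and so on. Write $1/y_i$ for the squared length of $v_i$ in the $i$-th lattice. Lifts of $v_1,\dots,v_g$ extend to a symplectic basis of $\Omega$. We may thus assume that $Y^{-1}$ is their Gram matrix. Inverting its Gram–Schmidt decomposition gives
$$Y=\sum_{i=1}^gy_i\,u_iu_i^{T}, \tag{5}$$
where the $u_i$ are the columns of an upper unitriangular matrix.

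Hermite's constant satisfies $\gamma_m\le1+m/4\le\kappa/4$ for $m\le2g$. Hence $1/y_i\le\kappa/4$. Also $v_i$ is a shortest vector of the sublattice spanned by $v_i,\dots,v_{i+m}$ in the $i$-th lattice. Hermite's inequality for that sublattice gives
$$y_i^{-m}\,y_{i+1}\cdots y_{i+m}\le(\kappa/4)^{m+1}. \tag{6}$$

Let $r\ge0$ be maximal with $y_1,\dots,y_r>1$. Let $y$ be their geometric mean, with $y=1$ if $r=0$. Split the remaining indices into consecutive blocks $i,\dots,i+m$ in which $y_i\le1$ and $y_{i+1},\dots,y_{i+m}>1$.

The product of $\max(y_j,y_j^{-1})$ over such a block is at most $(\kappa/4)^{m+1}$. For $m=0$ this was noted above, and for $m\ge1$ it follows from (6). Therefore
$$\prod_{i=1}^g\max(y_i,y_i^{-1})\le y^r(\kappa/4)^{g-r}.$$
Insert (5) into the theta series, take absolute values, and sum over $x_g,x_{g-1},\dots,x_1$ in this order. Lemma 7 gives
$$|\theta_L|^*(Z)\le2^{g\kappa}\prod_i\max(y_i,y_i^{-1})^{\kappa/2}.$$
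This proves (3).

For (4), assume $r>0$ and put $Y'=\sum_{i\le r}y_iu_iu_i^T$. This matrix is supported on the upper left $r\times r$ block, which has determinant $y^r$. Write $F(Z)=\sum_Ta(T)e^{\pi i\operatorname{tr}(TZ)}$, where $T$ runs over positive definite even integral matrices. Their principal minors are at least 1, so the inequality of arithmetic and geometric means gives $\operatorname{tr}(TY')\ge ry$.

It follows that $\tau\mapsto e^{-\pi iry\tau}F(Z+(\tau-i)Y')$ is bounded and holomorphic on $\operatorname{Im}\tau\ge\frac12$. On the boundary line, the imaginary part of the argument of $F$ has determinant $2^{-r}\det Y$. The maximum principle at $\tau=i$ gives
$$e^{\pi ry}|F(Z)|\le e^{\pi ry/2}(2^{-r}\det Y)^{-\kappa/2}\sup|F|^*,$$
which is (4). ∎

**Proposition 9.** Every $f\in H_g$ satisfies $\|f\|_\infty\le n^{g\kappa}(n/12)^{g^2}\|f\|_2$.

*Proof.* By Lemma 6, $f=\Theta_g^*F$, where $F=\Theta_gf'$ is a cusp form and $\|f'\|_2\le2^{g\kappa}a_g\|f\|_2$. We may assume $F\ne0$. Put
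$$S=2^{g\kappa}(\kappa/4)^{g\kappa/2}=\kappa^{g\kappa/2}.$$

Consider a point where $|F|^*$ is maximal. There (4) forces $r=0$ or $y\le\kappa\log2/\pi<\kappa/4$. By (3), $|\theta_L|^*\le S$ at that point for every $L$. Hence
$$\sup|F|^*\le S\|f'\|_1\le S\|f'\|_2.$$

At an arbitrary point, multiply (3) by (4) and use
$$(2y)^{\kappa/2}e^{-\pi y/2}\le\Big(\frac{2\kappa}{\pi e}\Big)^{\kappa/2}\le(\kappa/4)^{\kappa/2}.$$
This gives $|F|^*|\theta_L|^*\le S\sup|F|^*$ everywhere. Integrating, we obtain
$$|f(L)|=|\langle F,\theta_L\rangle|\le V_gS^2\|f'\|_2\le a_gV_g\,n^{g\kappa}\|f\|_2.$$
Finally, $a_g\le2^{-g}(\kappa/2\pi)^{g(g+1)/2}$ and $V_g\le2(g/\pi)^{g(g-1)/2}$. Since $g\le\kappa/3$, their product is at most $(\kappa/6)^{g^2}$. ∎

## 5. Mixing and frames

**Proof of Theorem 2.** For $n=8$ there is only one class, so assume $n\ge16$. The function $w$ is concave and positive on $[1,\kappa]$.

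Put $\delta_L=1_{\{L\}}/\mu(L)$, and let $\delta_L^{(g)}$ be its projection to $H_g$. Then $\|\delta_L\|_2^2=1/\mu(L)$, and
$$\frac{P_k(L,M)}{\mu(M)}-1=\sum_{g=1}^{\kappa}\langle P_k\delta_M^{(g)},\delta_L^{(g)}\rangle. \tag{7}$$

For $n=16$ we have $1/\mu<3$ and $w\ge2$. For $n=24$ we have $1/\mu<10^{17}$ and $w\ge7$. The bounds on $\mu$ come from the classifications in these ranks [CS, Ch. 16]. In both cases, Lemma 5 and Cauchy–Schwarz bound (7) by $2^{-n}$. From now on let $n\ge32$.

*Small depth.* For $g\le\kappa/3$, Proposition 9 gives $\|\delta_L^{(g)}\|_2\le n^{g\kappa}(n/12)^{g^2}$. Since $k\ge n^8$, the $g$-th term of (7) has absolute value at most
$$n^{-4w(g)}\,n^{2g\kappa}(n/12)^{2g^2}=n^{8-g(2\kappa-3g-6)}(n/12)^{2g^2}.$$

We have $(n/12)^{2g}\le(n/12)^{2\kappa/3}\le n^{\kappa-10}$. The last inequality says that $n^{10-\kappa/3}\le12^{2\kappa/3}$. This is trivial for $\kappa\ge30$, and for $16\le\kappa\le28$ it follows from $56^5<12^{10}$.

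So the term is at most $n^{8-g(\kappa+4-3g)}\le n^{7-\kappa}$. Here we used that $g(\kappa+4-3g)\ge\kappa+1$ on $[1,\kappa/3]$, by concavity.

*Large depth.* On $[\kappa/3,\kappa]$, concavity gives $w(g)\ge w(\kappa)=\kappa^2/4-3\kappa/2-2$. The mass formula is
$$m_n=\frac{|B_\kappa|}{2\kappa}\prod_{j=1}^{\kappa-1}\frac{|B_{2j}|}{4j},\qquad\frac{|B_{2j}|}{4j}=\frac{\zeta(2j)(2j-1)!}{(2\pi)^{2j}}. \tag{8}$$
For $2j\le n$ we have $|B_{2j}|/4j\le(n/17)^{2j}$. Indeed, the left side is less than 1 for $j\le8$, and for $j>8$ this follows from Stirling's bound and $2\pi e>17$. Thus $m_n\le(n/17)^{\kappa^2}$.

Minkowski's bound for finite subgroups of $GL_n(\mathbb Z)$ gives $|O(L)|\le(2n)!\le n^{2n}$. By Cauchy–Schwarz, the terms with $g>\kappa/3$ together contribute at most
$$n^{-\kappa^2+6\kappa+8}\,(n/17)^{\kappa^2}\,n^{2n}=n^{5n+8}\,17^{-\kappa^2}\le n^{7-\kappa}.$$
The last inequality holds at $n=32$ because $2^{885}<17^{256}$. It persists because $(5.5n+1)(\log n)/n^2$ is decreasing.

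Altogether, (7) has absolute value at most $n^{8-\kappa}\le2^{-n}$. In particular $P_k(L,M)>0$. Composing the inclusions along a chain of steps embeds $\sqrt k\,M$ in $L$. ∎

**Proof of Theorem 1.** Take $M=E_8^{n/8}$, which contains $\sqrt2\,\mathbb Z^n$. If $P_k(L,M)>0$, then $L$ has a $2k$-frame. This proves part 1.

For $k\ge n^4$, Theorem 2 applied to $k^2$ gives
$$\|P_k\delta_M-1\|_2^2=\frac{P_{k^2}(M,M)}{\mu(M)}-1\le2^{-n}.$$
The function $P_k\delta_M$ vanishes on the lattices with no $2k$-frame. This proves part 2.

For part 3, suppose $L$ has a $2k$-frame. Since $\mathbb Z^8$ contains a copy of $\sqrt2E_8$, the lattice $L$ contains a copy $N$ of $\sqrt{4k}\,M$.

Let $p^a$ exactly divide $4k$. By the Cartan decomposition for orthogonal similitudes, $L\otimes\mathbb Z_p$ has a hyperbolic basis $e_i,f_i$ such that $N\otimes\mathbb Z_p$ has basis $p^{a_i}e_i,\ p^{a-a_i}f_i$, with $0\le a_i\le a$. Replacing $a$ by $j$ and $a_i$ by $\min(a_i,j)$, for $j=0,\dots,a$, gives a chain of $p$-steps. Hence $P_{4k}(M,L)>0$.

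Each $p$-step has at most $p^{\kappa(\kappa-1)/2+3}$ choices. For $n\ge16$, there are therefore at most $(4k)^{\kappa^2/2}$ such classes $L$, each of measure at most $1/m_n$. By (8) and Stirling's formula,
$$m_n=\big(n/(2\pi e^{3/2})\big)^{\kappa^2}e^{O(n\log n)}.$$
Since $\sqrt{4k}<n/31$ and $2\pi e^{3/2}<29$, part 3 follows. ∎

## 6. The bound on the minimum weight

The reduction to formula (10) below follows [MOS, BSBM, HM1]. The new step is Lemma 10, which removes the restriction on $k$.

Put $q=e^{2\pi i\tau}$, $D=q\,d/dq$ and $Q=\prod_{m\ge1}(1-q^m)^{-1}$. Let $E_4=1+240q+\cdots$ be the theta series of $E_8$, and let $J=q^{-1}E_4^3Q^{24}$ be the modular invariant. Write $F\succeq0$ if all coefficients of $F$ are nonnegative. Define
$$f_a=\sum_{x\equiv a\ (2k)}q^{x^2/4k},\qquad\psi=f_0^8,\qquad W=\psi\,DE_4-E_4\,D\psi.$$

**Lemma 10.** For every $k\ge1$, we have $WQ^6\succeq0$.

*Proof.* We have
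$$f_0Df_a-f_aDf_0=\frac1{4k}\sum_{x\equiv0,\ y\equiv a\ (2k)}(y^2-x^2)\,q^{(x^2+y^2)/4k}.$$
Substitute $u=y+x$ and $v=y-x$. The pairs that occur are exactly those with $u\equiv v\equiv a$ or $u\equiv v\equiv a+2k$ modulo $4k$. Thus
$$f_0Df_a-f_aDf_0=\frac{\vartheta_a^2+\vartheta_{a+2k}^2}{4k},\qquad\vartheta_a=\sum_{u\equiv a\ (4k)}u\,q^{u^2/8k}.$$

Here $\vartheta_{-a}=-\vartheta_a$ and $\vartheta_0=\vartheta_{2k}=0$. For $0<a<2k$, the Weyl–Kac formula [Ka, Ch. 13] identifies $q^{-1/8}Q^3\vartheta_a$ with the normalized character of the irreducible $\widehat{\mathfrak{sl}}_2$-module of level $2k-2$ and highest weight $a-1$. Its coefficients are dimensions. Hence $Q^6(f_0Df_a-f_aDf_0)\succeq0$ for every $a$.

There is a Type II $\mathbb Z_{2k}$-code $C_8$ of length 8 [BDHO], and $E_4=\sum_{c\in C_8}\prod_if_{c_i}$. Therefore
$$W=\psi^2D(E_4/\psi)=f_0^7\sum_{c\in C_8}\sum_{i=1}^8(f_0Df_{c_i}-f_{c_i}Df_0)\prod_{l\ne i}f_{c_l}.$$
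The lemma follows. ∎

**Proof of Theorem 3.** Put $j=n/8$ and $s=\lfloor n/24\rfloor+1$, so that $0\le3s-j-1\le2$. Let $\theta$ be the theta series of $A(C)$. The series $\theta-\psi^j$ counts the vectors outside $\sqrt{2k}\,\mathbb Z^n$. It has nonnegative coefficients and vanishes to order exactly $d_E(C)/4k$.

Suppose $d_E(C)\ge4ks$. By Hecke's theorem, $\theta/E_4^j$ is a polynomial in $J^{-1}$ of degree less than $s$. Expand $(\psi/E_4)^j=1-\sum_{r\ge1}\beta_rJ^{-r}$. Comparing the terms of order less than $s$ gives
$$\theta-\psi^j=E_4^j\sum_{r\ge s}\beta_rJ^{-r}=\beta_sq^s+\big(\beta_{s+1}+(240j-744s)\beta_s\big)q^{s+1}+\cdots. \tag{9}$$
Lagrange inversion gives
$$\beta_r=\frac jr\,[q^r]\ \psi^{j-1}\,W\,E_4^{3r-j-1}Q^{24r}. \tag{10}$$

The series $WQ^6\succeq0$ begins with $240q$ if $k\ge2$, and with $224q$ if $k=1$. All coefficients of $Q^{24s-6}$ are positive. So $\beta_s>0$, and $d_E(C)=4ks$. This proves (1).

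Now suppose that $C$ is extremal and $n\ge600000$, so $s>25000$. The case $k=1$ is excluded by [Zh], so let $k\ge2$. Since $240j-744s\le-24s$, nonnegativity in (9) gives
$$\beta_{s+1}\ge24s\,\beta_s. \tag{11}$$

Let $G=\sum G_iq^i$ be the series in (10) for $r=s$. Factor it as $G=UR$, where
$$U=(1-q)^{-24(s-1)},\qquad R=\psi^{j-1}E_4^{3s-j-1}\,(WQ^{24})\,\big((1-q)Q\big)^{24(s-1)}\succeq0.$$
The ratio $U_i/U_{i-1}=(24(s-1)+i-1)/i$ is at least 24 for $1\le i\le s$, and at most $12s$ for $i\ge2$. Hence
$$G_i\ge24G_{i-1}\quad(i\le s),\qquad G_s\ge24^s,\qquad G_{s+1}\le12sG_s+R_{s+1}+24sR_s.$$

At $q=1/10$ we have $W\le\psi DE_4$, together with
$$f_0^{24}<1.62,\quad((1-q)Q)^{24}<1.31,\quad E_4<56,\quad DE_4<97,\quad Q^{24}<17.$$
Thus $R(1/10)\le10^7\cdot2.2^s$, and
$$R_{s+1}+24sR_s\le(10+24s)\,10^7\,22^s\le24^s.$$
So $G_{s+1}\le(12s+1)G_s$. Since $J\succeq0$, formula (10) now gives
$$\frac{\beta_{s+1}}{\beta_s}\le\frac{[q^s](GJ)}{G_s}\le12s+1+J\big|_{q=1/24}.$$

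By modular invariance, $J$ takes the same value at $q=1/24$ and at $q=e^{-4\pi^2/\log24}$. The latter point lies between $4\cdot10^{-6}$ and $5\cdot10^{-6}$, so this value is less than $251000$. With (11), we get $12s<251001$. This contradicts $s>25000$. ∎

**Proof of Corollary 4.** Let $k\ge n^8$. Every $L\in\mathcal X$ has minimum less than $2k$, so $d_E(C)=2k\min(A(C))$ for every Type II code $C$. By Theorem 1, every $L$ occurs as some $A(C)$. This proves part 1, and also part 2 when $k\ge n^8$.

For $n\ge600000$ there are no extremal codes, by Theorem 3. There are no extremal lattices either, since these require $n\le163264$ [JR]. This completes part 2.

Part 3 follows from the existence of extremal lattices in ranks 72 [Ne], 80 [BN] and 88 [R88].

For part 4, let $B$ be a binary Type II code and let $L$ have the largest possible minimum. Theorem 2 gives
$$\sqrt{2k}\,\mathbb Z^n\subset\sqrt k\,A(B)\subset L.$$
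The code $C$ defined by this frame contains $kb$ for every $0/1$ lift $b$ of a word of $B$. As $k$ is odd, the reduction of $C$ modulo 2 contains $B$. That reduction is self-orthogonal, so it equals $B$. ∎
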